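\documentclass{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\wt}{\operatorname{wt}}

\title{The Critical H\"older Exponent for Stochastic Heat Equations with Spatially Inhomogeneous or Colored Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\paragraph{Abstract.}
For every measure $\mu$ with a positive Frostman exponent, we find the H\"older index of the noise coefficient at which pathwise uniqueness is lost for the stochastic heat equation with white noise based on $\mu$. The index is $1-\frac1{2q_c}$, where $q_c$ is the infimum of those $q$ for which the line has covers by intervals $B_i$ with $\sum_i\mu(3B_i)^q/|B_i|$ arbitrarily small. It is not a function of the Hausdorff dimension of $\mu$. For noise with correlation $|x-y|^{-\alpha}$ on $\R^d$, the same method shows that pathwise uniqueness holds for all $\gamma$-H\"older coefficients if and only if $\gamma\ge\frac12+\frac\alpha4$. We also show that pathwise uniqueness fails, among nonnegative solutions, for the equation of catalytic super-Brownian motion with any Ahlfors regular catalyst of dimension less than one.

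\section{Introduction and Main Results}

The subject of this paper is the equation
\begin{equation}\label{SHE}
\frac{\partial}{\partial t}u(t,x)=\frac12\Delta u(t,x)+\sigma(t,x,u(t,x))\dot W,\qquad t\ge0,\ x\in\R^d.
\end{equation}
The noise is centered Gaussian and white in time, with
\[
E\big(W_t(\phi)^2\big)=t\|\phi\|_\Gamma^2,\qquad \|\phi\|_\Gamma^2:=\iint\phi(x)\phi(y)\,\Gamma(dx,dy).
\]
We treat two kinds of covariance.
\begin{itemize}
\item[\bf(W)] \emph{White noise based on a measure.} Here $d=1$ and $\|\phi\|^2_\Gamma=\int\phi^2d\mu$, where $\mu\neq0$ and, for some $\eta\in(0,1]$,
\begin{equation}\label{frost}
\mu(B(x,r))\le Cr^\eta,\qquad x\in\R,\ r\le1.
\end{equation}
\item[\bf(R)] \emph{Colored noise of Riesz type.} Here $d\ge1$, $0<\alpha<2\wedge d$ and $\Gamma=k(x,y)\,dx\,dy$. The symmetric kernel $k$ satisfies $0\le k\le C(1+|x-y|^{-\alpha})$, and $k\ge c|x-y|^{-\alpha}$ for $|x-y|\le1$.
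\end{itemize}
In case (W) with $\sigma=\sqrt u$, nonnegative solutions are densities of super-Brownian motion with catalyst $\mu$ (Z\"ahle \cite{Z}).

We ask for which $\gamma$ the $\gamma$-H\"older continuity of $\sigma$ in $u$ implies pathwise uniqueness. For one-dimensional stochastic differential equations the answer is $\gamma\ge1/2$ \cite{YW}. For case (W) with $\mu(dx)=dx$ it is $\gamma\ge3/4$: Mytnik and Perkins \cite{MP} proved uniqueness above $3/4$, Mueller, Mytnik and Perkins \cite{MMP} gave counterexamples below it, and Li, Xiong and Yang \cite{LXY} recently settled the endpoint.

Neuman \cite{N} considered the class $M_f^\eta$, $0<\eta<1$, of finite measures that have carrying dimension $\eta$ and satisfy \eqref{frost} with every exponent smaller than $\eta$. He proved pathwise uniqueness for
\begin{equation}\label{neuman}
\gamma>1-\frac{\eta}{2(\eta+1)}
\end{equation}
and asked whether this is optimal. In case (R), Mytnik, Perkins and Sturm \cite{MPS} obtained uniqueness for $\gamma>\frac12+\frac\alpha2$. Rippl and Sturm \cite{RS} improved this to $\gamma>\frac12+\frac\alpha4$, as conjectured in \cite{MP}. We know of no published proof that this bound is sharp. Pathwise nonuniqueness has recently been proved for the density of ordinary super-Brownian motion \cite{SBM} and for stochastic Volterra equations \cite{H,N26,XZ}.

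\paragraph{Notation.}
Balls are open, and $cB$ is the ball with the center of $B$ and $c$ times its radius. We write $G_t$ for both the heat kernel and the semigroup of $\frac12\Delta$, and
\[
\cG g(t,x)=\int_0^tG_{t-s}g_s(x)\,ds .
\]
The norm of $L^p(\Omega)$ is $\|\cdot\|_p$, and that of $L^1(\R^d)$ is $\|\cdot\|_{L^1}$. The space $\mathcal C_{tem}$ consists of the continuous $f$ with $\sup_x|f(x)|e^{-\lambda|x|}<\infty$ for all $\lambda>0$, and carries the topology of these norms. For $\gamma\in(0,1)$ we always put
\[
q=\frac1{2(1-\gamma)} .
\]

\begin{definition}
A solution of \eqref{SHE} with initial condition $u_0\in\mathcal C_{tem}$ is an adapted process with paths in $\mathcal C(\R_+,\mathcal C_{tem})$, on a filtered space carrying $W$, such that
\[
u(t,x)=G_tu_0(x)+\int_0^t\!\!\int G_{t-s}(x-y)\sigma(s,y,u(s,y))\,W(ds,dy)\quad\text{a.s., for all }t,x.
\]
Pathwise uniqueness means that two solutions on the same filtered space, with the same $W$ and the same deterministic $u_0$, coincide a.s.
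\end{definition}

We use the hypotheses of \cite{MP,N} on the coefficient. We call $\sigma$ \emph{$\gamma$-H\"older} if it is continuous and for each $T$ there is a $C$ such that, for $t\le T$,
\begin{equation}\label{holder}
|\sigma(t,x,u)|\le C(1+|u|),\qquad
|\sigma(t,x,u)-\sigma(t,x,u')|\le Ce^{C|x|}(1+|u|+|u'|)^C|u-u'|^\gamma .
\end{equation}
This condition becomes weaker as $\gamma$ decreases.

\paragraph{Convention.} The positive constants $c$ and $C$ may differ from one occurrence to the next.

\begin{definition}
For $\mu$ as in (W) and $p>0$ let
\[
\cH_p(\mu)=\inf\Big\{\sum_i\frac{\mu(B(x_i,3r_i))^p}{r_i}\ :\ \R=\bigcup_iB(x_i,r_i),\ r_i\le1\Big\}.
\]
Put $q_c(\mu)=\inf\{p:\cH_p(\mu)=0\}$ and $\displaystyle\gamma_c(\mu)=1-\frac1{2q_c(\mu)}$.
\end{definition}

This is a variant of Olsen's multifractal Hausdorff measure \cite{O} with parameters $(p,-1)$. By \eqref{frost}, $\cH_p(\mu)=0$ for all $p>q_c(\mu)$. Our main result identifies the threshold for each individual measure, with no assumption of regular scaling.

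\begin{theorem}\label{thW}
Assume (W).
\begin{itemize}
\item[\bf(a)] If $\gamma>\gamma_c(\mu)$, then pathwise uniqueness holds for every $\gamma$-H\"older $\sigma$.
\item[\bf(b)] If $\frac12\le\gamma<\gamma_c(\mu)$, then \eqref{SHE} with $\sigma=|u|^\gamma$ and $u_0=0$ has a solution that is nonzero with positive probability. Thus both pathwise uniqueness and uniqueness in law fail.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
\begin{itemize}
\item[\bf(a)] Under \eqref{frost}, $\frac34\le\gamma_c(\mu)\le1-\frac\eta{2(\eta+1)}$. If $\limsup_{r\to0}\frac{\log\mu(B(x,r))}{\log r}\le\eta'$ on a set of positive $\mu$-measure, then $\gamma_c(\mu)\ge1-\frac{\eta'}{2(\eta'+1)}$.
\item[\bf(b)] For each $\eta\in(0,1)$, the values of $\gamma_c$ on $M_f^\eta$ fill the whole interval $\big[\frac34,1-\frac\eta{2(\eta+1)}\big]$.
\item[\bf(c)] If $\mu$ is a nonatomic self-similar measure with weights $p_i>0$, ratios $l_i$ and strong separation, then $q_c$ is the root of $\sum_ip_i^{\,q_c}/l_i=1$.
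\item[\bf(d)] If $\mu(dx)=|x|^{-a}dx$ with $0\le a<1$, then $\gamma_c(\mu)=\max\{\frac34,\frac{1+a}2\}$.
\end{itemize}
\end{corollary}

So the answer to Neuman's question depends on the measure. The bound \eqref{neuman} is optimal when the packing dimension of $\mu$ also equals $\eta$, but not in general. Some measures of arbitrarily small Hausdorff dimension have threshold $3/4$. By (d), the behavior of $\mu$ at a single point can destroy uniqueness.

The same proof settles the colored case in all dimensions, including the endpoint.

\begin{theorem}\label{thR}
Assume (R), and put $\gamma_c=\frac12+\frac\alpha4$.
\begin{itemize}
\item[\bf(a)] If $\gamma\ge\gamma_c$, then pathwise uniqueness holds for every $\gamma$-H\"older $\sigma$.
\item[\bf(b)] If $\frac12\le\gamma<\gamma_c$, then \eqref{SHE} with $\sigma=|u|^\gamma$ and $u_0=0$ has a solution that is nonzero with positive probability.
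\end{itemize}
\end{theorem}

Our last theorem concerns nonnegative solutions.

\begin{theorem}\label{thP}
Assume (W). Suppose that $\mu((x_1,x_0))=0$ for some $x_1<x_0$, and that $\mu([x_0,x_0+r])\ge cr^{\eta'}$ for small $r$, where $\eta'<1$. Let $\frac12\le\gamma<1-\frac{\eta'}2$ and $\sigma=|u|^\gamma$. Then, for some compactly supported $u_0\ge0$, there are two nonnegative solutions with initial condition $u_0$ and the same noise that differ with positive probability.
\end{theorem}

With $\gamma=1/2$ this covers catalytic super-Brownian motion for every Ahlfors regular catalyst of dimension in $(0,1)$, after a reflection if necessary. The Cantor measure is an example.

\begin{remark}
We do not decide the case $\gamma=\gamma_c(\mu)$ for a general $\mu$. Nor do we claim that the range in Theorem \ref{thP} is the largest possible.
\end{remark}

The two halves of Theorem \ref{thW} are linked by the max-flow min-cut theorem. A cheap cover proves uniqueness. If there is none, then the dyadic tree carries a flow, which tells us where to inject mass in order to create a nonzero solution.

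Several ingredients come from earlier work. Comparing the difference of two solutions with a linear equation with truncated multiplier is the idea of \cite{LXY}. We turn it into a local inequality, which can be summed over balls of unequal sizes with the partition of unity of Harvey and Polking \cite{HP}. Nonuniqueness through interlaced small immigrations goes back to \cite{BMP,MMP,C}. We replace the cluster analysis of those papers by an induction over scales. Lemma \ref{tilt} is in the spirit of the change of measure in \cite{DGLT}, and the supermartingale in Section \ref{secX} is modeled on Neveu's proof of hypercontractivity \cite{Nev}.

Section \ref{secmain} reduces the theorems to two propositions, which Section \ref{secheur} explains informally. They are proved in Sections \ref{seclin}--\ref{secX}. Corollary \ref{cor} is proved in Section \ref{seccor}.

\section{Proof of Theorems \ref{thW}, \ref{thR} and \ref{thP}}\label{secmain}

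For uniqueness we may assume $\gamma<1$, and $\gamma=\gamma_c$ in case (R). Let $u^1,u^2$ be solutions with the same noise and initial condition. Let
\[
\tau_R=R\wedge\inf\Big\{t:\sup_x\,(|u^1|+|u^2|)(t,x)e^{-|x|}>R\Big\},
\]
so that $\tau_R\uparrow\infty$. For a fixed large $R$ put
\[
D_s(y)=\1_{\{s\le\tau_R\}}\big(\sigma(s,y,u^1(s,y))-\sigma(s,y,u^2(s,y))\big),\qquad
w_t(x)=\int_0^t\!\!\int G_{t-s}(x-y)D_s(y)W(ds,dy).
\]
Then $w=u^1-u^2$ up to time $\tau_R$, and by \eqref{holder}
\begin{equation}\label{Dbound}
|D_s(y)|\le Ce^{C|y|}\big(1\wedge|w_s(y)|^\gamma\big).
\end{equation}
We must show that $w=0$. Consider the linear functional
\[
\cD_t(\phi)=\langle E|w_t|,\phi\rangle-\frac12\int_0^t\langle E|w_s|,\Delta\phi\rangle\,ds .
\]
We say that $\phi$ is a \emph{bump} for a ball $B$ of radius $r$ if $\phi\in\mathcal C_c^\infty(2B)$, $0\le\phi\le1$ and $|\Delta\phi|\le r^{-2}$.

\begin{proposition}\label{local}
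Fix $t>0$. The following bounds hold uniformly over all balls $B$ of radius $r\le1$ in a given bounded set, and all bumps $\phi$ for $B$.
\begin{itemize}
\item[\bf(a)] In case (W), $\cD_t(\phi)\le C_\eps r^{-1}\mu(3B)^{q-\eps}$ for each $\eps\in(0,q)$.
\item[\bf(b)] In case (R) with $\gamma=\gamma_c$,
\[
\cD_t(\phi)\le Cr^{d+2}+Cr^{d/2}\Big(\int_0^t\!\!\int_{3B}P\big(0<|w_s(y)|<Cr^2\big)\,dy\,ds\Big)^{1/2}.
\]
\end{itemize}
\end{proposition}

\paragraph{Proof of Theorems \ref{thW}(a) and \ref{thR}(a).}
We claim that $\cD_t(\phi)\le0$ for all nonnegative $\phi\in\mathcal C_c^\infty$. Let $B_1,\dots,B_N$ cover the support of $\phi$, with radii $1\ge r_1\ge\dots\ge r_N$. Take standard cutoffs $\psi_i\in\mathcal C_c^\infty(2B_i)$, with values in $[0,1]$ and equal to $1$ on $B_i$. Then
\[
\phi=\sum_i\phi_i,\qquad \phi_i=\phi\,\psi_i\prod_{j<i}(1-\psi_j).
\]
Suppose that, for each $\rho$, every point lies in a bounded number of the balls $2B_j$ with $r_j\in[\rho,2\rho]$. Summing over dyadic $\rho$ gives $\sum_{j\le i}|\nabla^l\psi_j|\le Cr_i^{-l}$ for $l=1,2$. Hence $\phi_i/C$ is a bump for $B_i$, with $C$ independent of the cover.

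In case (W) choose $\eps$ with $q-\eps>q_c$. Take a cover for which $\sum r_i^{-1}\mu(3B_i)^{q-\eps}$ is as small as we please, and extract a minimal finite subcover of the support of $\phi$. No point lies in three of its intervals, so the overlap condition holds. The claim follows from Proposition \ref{local}(a).

In case (R) use $O(r^{-d})$ balls of radius $r$ centered on a lattice. Proposition \ref{local}(b) and the Cauchy--Schwarz inequality give, for a fixed bounded set $S$,
\[
\cD_t(\phi)\le Cr^2+C\Big(\int_0^t\!\!\int_SP\big(0<|w_s(y)|<Cr^2\big)\,dy\,ds\Big)^{1/2}.
\]
This tends to $0$ with $r$, by dominated convergence.

Since $E|w_s(x)|\le Ce^{C|x|}$ on bounded time intervals, the claim extends to $\phi=\exp(-\lambda\sqrt{1+|x|^2})$ for large $\lambda$. For this function $\Delta\phi\le C\phi$, and Gronwall's lemma gives $w=0$. \qed

\medskip
We turn to nonuniqueness. Given a smooth Lipschitz function $\sigma_n$ with $\sigma_n(0)=0$ and a bounded deterministic $g$, let $u_n[g]$ be the solution of
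\begin{equation}\label{forced}
\partial_tu=\tfrac12\Delta u+g+\sigma_n(u)\dot W,\qquad u(0)=0.
\end{equation}

\begin{proposition}\label{constr}
\begin{itemize}
\item[\bf(a)] Assume (W) or (R), and $\frac12\le\gamma<\gamma_c$. There are $t_*,\mathsf m>0$, smooth Lipschitz functions $\sigma_n$, and bounded functions $f_n$ supported in a fixed bounded subset of $[0,t_*]\times\R^d$, such that
\begin{gather}
0\le\sigma_n(u)\le|u|^\gamma,\qquad \iint|f_n|=\mathsf m,\qquad \sigma_n\to|\cdot|^\gamma\ \text{ and }\ \cG f_n\to0\ \text{ uniformly},\notag\\
E\|u_n[f_n](t_*)\|_{L^1}\ge\mathsf m/2 .\label{big}
\end{gather}
\item[\bf(b)] Under the hypotheses of Theorem \ref{thP}, the same holds with $u_n[f_n^+]-u_n[f_n^-]$ in place of $u_n[f_n]$ in \eqref{big}. Moreover, $t_*$ can be taken arbitrarily small, $\mathsf m=0.98\,t_*$, and $|f_n|\le0.99\,|I_n|^{-1}\1_{I_n}(x)$ for intervals $I_n$ shrinking to $x_0$.
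\end{itemize}
\end{proposition}

\paragraph{Proof of Theorems \ref{thW}(b) and \ref{thR}(b).}
Put $u_n=u_n[f_n]$. We pass to the limit as in the usual proof of weak existence \cite{S,Z,MPS}. The $\sigma_n$ have uniformly linear growth, so on bounded time intervals all moments of $u_n(t,x)$ are bounded uniformly in $(n,t,x)$. The stochastic convolutions $u_n-\cG f_n$ then satisfy Kolmogorov's criterion uniformly, and are tight in $\mathcal C(\R_+,\mathcal C_{tem})$.

Regard $W$ as a countable family of Brownian motions, and let $(u,W)$ be a subsequential limit in law of $(u_n,W)$. In the filtration of the pair, $W$ is a noise with covariance $\Gamma$. For $\phi,\psi\in\mathcal C_c^\infty$, the process $\langle u_t,\phi\rangle-\frac12\int_0^t\langle u_s,\Delta\phi\rangle ds$ is a martingale. Its quadratic variation is $\int_0^t\|\phi|u_s|^\gamma\|_\Gamma^2ds$, and its covariation with $W(\psi)$ is $\int_0^t(\phi|u_s|^\gamma,\psi)_\Gamma ds$. It therefore equals $\int_0^t\!\int\phi|u|^\gamma dW$. This is the weak form of \eqref{SHE} with $u_0=0$, which is equivalent to the mild form.

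By \eqref{contr} below, $E|u_n|\le\cG|f_n|$, and the right side has uniformly Gaussian tails. Together with the moment bounds, this lets us pass to the limit in \eqref{big}. Hence $E\|u(t_*)\|_{L^1}\ge\mathsf m/2$. \qed

\paragraph{Proof of Theorem \ref{thP}.}
Take a continuous $u_0\ge0$, supported in $(x_1,x_0]$ and equal to $x_0-x$ just to the left of $x_0$. Let $H$ solve the heat equation on $(x_1,x_0)$ with initial condition $u_0$ and zero boundary values, and extend it by zero. On the whole line,
\[
\partial_tH=\tfrac12\Delta H-J,\qquad J_t=j_0(t)\delta_{x_0}+j_1(t)\delta_{x_1}.
\]
The fluxes $j_0,j_1$ are bounded and nonnegative, with $j_0(0+)=\frac12$ and $j_1(0+)=0$. Apply Proposition \ref{constr}(b) with $t_*$ so small that $j_0\ge0.495$ and $j_0+j_1\le0.51$ on $[0,t_*]$.

Define $J_n$ by spreading the first atom of $J$ uniformly over $I_n$ and the second over $[x_1,x_1+|I_n|]$. Put
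\[
g_n^\pm=J_n\pm\tfrac12f_n=f_n^\pm+\big(J_n-\tfrac12|f_n|\big).
\]
The last bracket is nonnegative, and its integral over $[0,t_*]\times\R$ is at most $0.02\,t_*$. Corollary \ref{comp} therefore gives $u_n[g_n^\pm]\ge0$ and
\[
E\big\|(u_n[g_n^+]-u_n[g_n^-])(t_*)\big\|_{L^1}\ge0.49\,t_*-0.04\,t_* .
\]
Both $\cG g_n^+$ and $\cG g_n^-$ converge to $\cG J=G_tu_0-H$, uniformly on bounded time intervals.

Pass to a joint limit as in the preceding proof. We get nonnegative $v^+,v^-$ that differ with positive probability and satisfy
\[
v^\pm=G_tu_0-H+\int_0^t\!\!\int G_{t-s}(\cdot-y)\,v^\pm(s,y)^\gamma\, W(ds,dy)
\]
with the same $W$. Since $H=0$ $\mu$-a.e., both $H+v^+$ and $H+v^-$ solve \eqref{SHE}. \qed

\section{Heuristics for the Proof of Propositions \ref{local} and \ref{constr}}\label{secheur}

Nothing in this section is used in the proofs. Take a cube $I$ of side $r$. Let $\nu(I)$ be the variance that additive noise builds up there in time $r^2$. It is about $\mu(I)$ in case (W) and $r^{2-\alpha}$ in case (R). A difference of size $a$ between two solutions produces fluctuations of size $a^\gamma\nu(I)^{1/2}$. These dominate when $a<\nu(I)^q$, so the natural unit of mass in $I$ is $r^d\nu(I)^q$.

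Above the level $\nu(I)^q$ the equation for the difference is effectively linear, and a linear equation does not increase $E\int|w|$. So at most one unit of mass is created in $I$ in each period $r^2$. The rate of creation is thus at most $r^{d-2}\nu(I)^q$, and we may add these rates over any cover.

If no cover is cheap, there is a measure $\kappa$ with $\kappa(I)\ll r^{d-2}\nu(I)^q$ for all small $I$. Inject mass at rate $\kappa$, with rapidly alternating signs. Each parabolic box then receives much less than one unit. The noise usually destroys this mass, but expectations are preserved, so with small probability the mass grows to a full unit. Two such survivors rarely occur close together. Positive and negative mass therefore seldom cancel at any scale, although the injection tends weakly to zero.

\section{Some Bounds for the Heat Kernel and the Linear Equation}\label{seclin}

Put $\eta=2-\alpha$ in case (R). In both cases, for $s$ in a bounded interval and $\lambda\ge0$,
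\begin{equation}\label{hk}
\sup_x\|G_s(x-\cdot)\|_\Gamma^2\le Cs^{\eta/2-1},\qquad G_s(z)e^{\lambda|z|}\le Ce^{\lambda^2s}G_{2s}(z).
\end{equation}
Since $\Gamma\ge0$, the Burkholder and Minkowski inequalities give, for predictable $F$ and $p\ge2$,
\begin{equation}\label{bdg}
\Big\|\int_0^t\!\!\int F\,dW\Big\|_p^2\le C_p\int_0^t\big\|\,y\mapsto\|F_s(y)\|_p\big\|_\Gamma^2\,ds,\qquad C_2=1.
\end{equation}

We say that a random field has \emph{exponential order} if its $L^2(\Omega)$ norm is at most $Ce^{C|x|}$ on bounded time intervals. By \eqref{hk}, \eqref{bdg} and Picard iteration, the linear and Lipschitz equations below have unique solutions of exponential order. Suppose that the data are bounded with compact support and that the coefficient vanishes at $0$. The same estimates then show that all moments of the solution decay faster than any exponential in $x$. In that case the weak form of the equation holds for test functions of linear growth, and the stochastic integrals are true martingales.

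The next lemma is proved in \cite[Proposition 2.1]{LXY} for homogeneous white noise.

\begin{lemma}\label{linear}
Let $\beta$ be bounded, predictable and continuous in $x$. Let $z_0$ be $\cF_0$-measurable and $g$ predictable, both of exponential order. Let $z$ solve $\partial_tz=\frac12\Delta z+g+\beta z\dot W$. If $z_0,g\ge0$, then $z\ge0$. In general,
\[
E|z_t|\le G_tE|z_0|+\cG(E|g|)(t).
\]
\end{lemma}

\begin{proof}
Let $\bar z$ be the solution with data $|z_0|,|g|$. The first assertion gives $\bar z\pm z\ge0$, and the second follows by taking expectations.

For the first assertion we may assume, by truncation, that $z_0$ and $g$ are bounded with compact support. Let $z^\eps$ be the solution driven by $W^\eps(\psi)=W(G_\eps\psi)$. This noise has a bounded covariance function, so the classical maximum principle applies \cite{K}: It\^o's formula for the squared $L^2(\R^d)$ norm of $(z^\eps)^-$ and Gronwall's lemma give $z^\eps\ge0$.

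By \eqref{hk} and \eqref{bdg}, the function $\delta_\eps(t)=\sup_xE|z^\eps_t(x)-z_t(x)|^2$ is locally bounded uniformly in $\eps\le1$, and
\[
\delta_\eps(t)\le C\int_0^t(t-s)^{\eta/2-1}\delta_\eps(s)\,ds+2\int_0^t\sup_xE\big\|(G_\eps-1)[G_{t-s}(x-\cdot)\beta_sz_s]\big\|_\Gamma^2\,ds .
\]
The last integrand is at most $C(t-s)^{\eta/2-1}$. For $0<s<t$ it tends to $0$. Indeed, $y\mapsto\beta_s(y)z_s(y)\in L^2(\Omega)$ is continuous and vanishes at infinity, and so is uniformly continuous. Gronwall's lemma, applied to $\limsup_{\eps\to0}\delta_\eps$, shows that $z^\eps\to z$.
\end{proof}

\begin{corollary}\label{comp}
Let $u=u_n[g]$ and $u'=u_n[g']$. If $g\le g'$, then $u\le u'$. For arbitrary $g,g'$, $s\le t$ and $F\in\cF_s$,
\begin{equation}\label{contr}
E\big[|u_t-u'_t|;F\big]\le G_{t-s}E\big[|u_s-u'_s|;F\big]+\int_s^tG_{t-s'}|g_{s'}-g'_{s'}|\,ds' .
\end{equation}
\end{corollary}

\begin{proof}
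Apply Lemma \ref{linear} from time $s$ to $\1_F(u'-u)$, with $\beta=\int_0^1\sigma_n'(u+\lambda(u'-u))d\lambda$.
\end{proof}

Note that \eqref{contr} does not involve the Lipschitz constant of $\sigma_n$.

\section{Local Bounds on the Difference of Solutions}

This section contains the proof of Proposition \ref{local}.

\paragraph{Step 1. A corrector.}
By \eqref{Dbound}, $|D|\le\Lambda|w|^\gamma$ on $3B$, with $\Lambda$ independent of $B$. Let $v>0$ be any number such that
\begin{equation}\label{vdef}
\sup_x\int_0^te^{-2s/r^2}\|G_s(x-\cdot)\1_{3B}\|_\Gamma^2\,ds\le v .
\end{equation}
Put $a=(4\Lambda^2v)^q$, so that $\Lambda a^{\gamma-1}\sqrt v=\frac12$. Take a continuous $\chi$ with $\1_{\frac52B}\le\chi\le\1_{3B}$, and set
\[
\beta=\frac{\chi Dw}{w^2\vee a^2},\qquad \tilde D=\chi D-\beta w .
\]
Then
\[
|\beta|\le\Lambda a^{\gamma-1}\1_{3B},\qquad |\tilde D|\le\Lambda a^\gamma\1_{3B}\1_{\{0<|w|<a\}} .
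\]
Let $\zeta$ solve
\[
\partial_t\zeta=\tfrac12\Delta\zeta-r^{-2}\zeta+(\beta\zeta+\tilde D)\dot W,\qquad\zeta_0=0.
\]
By \eqref{bdg} and \eqref{vdef}, the finite number $S=\sup_{s\le t,\,x}\|\zeta_s(x)\|_2$ satisfies $S\le\frac12(S+a)$. Hence $S\le a$.

\paragraph{Step 2. The corrected difference.}
The field $z=w-\zeta$ satisfies
\[
\partial_tz=\tfrac12\Delta z+r^{-2}\zeta+\big(\beta z+(1-\chi)D\big)\dot W .
\]
On an interval $[s,s+h]\subset[0,t]$ write $z=z'+z''$. Here $z'$ starts from $z_s$ and solves this equation without the term $(1-\chi)D$. Thus $z''$ starts from $0$ and solves it without the term $r^{-2}\zeta$.

Let $\Psi(x)=\exp(h^{-1/2}\operatorname{dist}(x,2B))$. By \eqref{hk}, $G_{s'}(x-y)\Psi(y)\le C\Psi(x)G_{2s'}(x-y)$ for $s'\le h$. For fixed $B$ and small $h$, \eqref{Dbound} gives $|(1-\chi)D|\le Ce^{-r/(4\sqrt h)}\Psi$. So the finite number $S''=\sup\|z''\|_2/\Psi$ satisfies
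\[
S''\le Ch^{\eta/4}\big(\Lambda a^{\gamma-1}S''+e^{-r/(4\sqrt h)}\big).
\]
It follows that $\|z''\|_2=o(h)$ on $2B$, uniformly in $s$. Lemma \ref{linear}, applied to $z'$, now yields
\[
\langle E|z_{s+h}|,\phi\rangle\le\langle E|z_s|,G_h\phi\rangle+r^{-2}\int_s^{s+h}\langle E|\zeta_{s'}|,G_{s+h-s'}\phi\rangle\,ds'+o(h).
\]
Sum over a partition of $[0,t]$ and let $h\to0$. Since $E|z|$ is continuous and grows at most exponentially, we get
\[
\langle E|z_t|,\phi\rangle-\frac12\int_0^t\langle E|z_s|,\Delta\phi\rangle\,ds\le r^{-2}\int_0^t\langle E|\zeta_s|,\phi\rangle\,ds .
\]
Now use $\big||w|-|z|\big|\le|\zeta|$ and the definition of a bump. This gives
\begin{equation}\label{defect}
\cD_t(\phi)\le\int_{2B}E|\zeta_t|\,dx+2r^{-2}\int_0^t\!\!\int_{2B}E|\zeta_s|\,dx\,ds\le Cr^{d-2}v^q .
\end{equation}

\paragraph{Step 3. The choice of $v$.}
In case (W), for $\eps'\in(0,1)$,
\[
\|G_s(x-\cdot)\1_{3B}\|_\Gamma^2\le C\min\{\mu(3B)s^{-1},s^{\eta/2-1}\}\le C\mu(3B)^{1-\eps'}s^{\eps'\eta/2-1}.
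\]
So every $v>C_{\eps'}\mu(3B)^{1-\eps'}$ satisfies \eqref{vdef}. Taking $\eps'=\eps/q$ in \eqref{defect} proves (a).

In case (R), the inequality $2|F(y)F(y')|\le F(y)^2+F(y')^2$ gives
\[
\|G_s(x-\cdot)F\|_\Gamma^2\le C_0s^{-\alpha/2}G_s(F^2)(x),\qquad s\le t .
\]
Take $v=C_0\int_0^\infty e^{-2s/r^2}s^{-\alpha/2}ds=Cr^{2-\alpha}$. Since $\gamma=\gamma_c$, we have $a=Cr^2$.

Let $\|\cdot\|_*$ be the norm of $L^2(\Omega\times[0,t]\times\R^d)$. Integrating the It\^o isometry over space and time gives
\[
\|\zeta\|_*\le\sqrt v\,\|\beta\zeta+\tilde D\|_*\le\tfrac12\|\zeta\|_*+\tfrac a2\|\1_{3B}\1_{\{0<|w|<a\}}\|_* ,
\]
where the middle term is finite. Hence $\|\zeta\|_*\le a\|\1_{3B}\1_{\{0<|w|<a\}}\|_*$. By the Cauchy--Schwarz inequality, the middle expression in \eqref{defect} is at most $Cr^da+Cr^{d/2-2}\|\zeta\|_*$. This proves (b). \qed

\section{Proof of Proposition \ref{constr}}

We prove both parts together. For a half-open dyadic cube $I$ with side $r\le1$ and center $x_I$, put
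\[
\nu(I)=\mu(B(x_I,3r)),\quad\xi=0\quad\text{in case (W)};\qquad
\nu(I)=r^{2-\alpha},\quad\xi=q(2-\alpha)\quad\text{in case (R)}.
\]
Thus $\nu(I)^q\le Cr^\xi$. A \emph{flow} is a nonzero function $\kappa\ge0$ on the dyadic subcubes of a unit dyadic cube that is additive under subdivision.

\begin{lemma}
There are $\theta\in(0,2-\xi]$ and a flow $\kappa$ such that, for all sufficiently small dyadic cubes,
\begin{equation}\label{flow}
\kappa(I)\le r^{d-2+\theta}\nu(I)^q .
\end{equation}
In part (b) one can take $\kappa(I)=0.98\,\1_{\{x_0\in I\}}$.
\end{lemma}

\begin{proof}
In case (R) take Lebesgue measure and $\theta=2-\xi$, which is positive because $\gamma<\gamma_c$. In part (b) we have $\eta'q<1$, and any $\theta<1-\eta'q$ works.

In part (a), case (W), choose $p\in(q,q_c)$ and give $I$ the capacity $r^{-1}\nu(I)^p$. We have $\cH_p(\mu)>0$. By countable subadditivity, there is a unit dyadic interval whose finite dyadic partitions all have total capacity at least some $c>0$. Apply the max-flow min-cut theorem to the first $n$ generations of its dyadic tree, and let $n\to\infty$ along a diagonal subsequence. This gives a flow with
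\[
\kappa(I)\le r^{-1}\nu(I)^p\le Cr^{-1+\eta(p-q)}\nu(I)^q .
\]
Divide it by $C$.
\end{proof}

\paragraph{Scales.}
Fix a small $\delta>0$, depending only on $d,\alpha,q,\theta$. Then take a sufficiently small power of two $r_0$. Let $r_k$ be the largest power of two not exceeding $r_{k-1}^{1+\delta}$. Let $K_k$ be the smallest power of two that is at least $r_k^{-\delta^3}$. Then
\begin{equation}\label{scales}
r_k^{-\delta/2}\le r_{k-1}/r_k\le2r_k^{-\delta},\qquad\prod_{i\le k}K_i\le r_k^{-4\delta^2},
\end{equation}
and $\sum_kK_k^{-1/2}\to0$ as $r_0\to0$. Put
\[
T_k=K_k^4r_k^2,\qquad L_k=T_k-K_k^2r_k^2,\qquad
c_k=\begin{cases}K_k^{4d}&\text{in part (a)},\\1&\text{in part (b)}.\end{cases}
\]
From now on, constants do not depend on $r_0$, $k$, $n$ or the box under consideration. The symbol $O(r^\infty)$ denotes a quantity bounded by $C_Nr^N$ for every $N$. A sum of $r^{-C}$ such quantities is again $O(r^\infty)$.

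\paragraph{Boxes.}
A box of level $k$ has the form $[t,t+L_k)\times I$, where $I$ is a dyadic cube of side $r_k$ with $\kappa(I)>0$. The only box of level $0$ is $Q_0=[0,L_0)\times I_0$, where $I_0$ maximizes $\kappa$ among the cubes of side $r_0$. The children of a box $[t,t+L_{k-1})\times I$ of level $k-1$ are defined as follows.
\begin{enumerate}
\item Sort the subcubes $I'\subset I$ of side $r_k$ with $\kappa(I')>0$ into $c_k$ classes, so that distinct centers in one class are at least $K_k^4r_k$ apart. In part (a), reduce the lattice coordinates modulo $K_k^4$. In part (b) there is only one subcube.
\item Cut $[t,t+L_{k-1})$ into intervals of length $T_k$, called \emph{rounds}. Allot $L_{k-1}/(c_kT_k)$ rounds to each class. This number is an even integer, by \eqref{scales} and because $L_{k-1}$ is a multiple of $r_{k-1}^2$.
\item For each round $[s,s+T_k)$ and each $I'$ in its class, $Q'=[s,s+L_k)\times I'$ is a child. Put $t_{Q'}=s+T_k$.
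\end{enumerate}
We also put $t_{Q_0}=t_*=L_0$. The boxes of level $k$ are disjoint, and there are at most $r_k^{-d-2}$ of them.

A box $Q$ of level $k$ over the cube $I$ has the weight
\[
\wt(Q)=\lambda_kL_k\,\kappa(I),\qquad\lambda_k=\prod_{i=1}^k\frac{c_iT_i}{L_i}.
\]
The weights of the children of $Q$ add up to $\wt(Q)$. By \eqref{scales} and \eqref{flow},
\begin{equation}\label{weights}
\lambda_kL_k\le r_k^{2-\delta},\qquad\wt(Q)\le Cr_k^{d+\xi+\theta-\delta},\qquad\mathsf m:=\wt(Q_0)\ge cr_0^{d+2}.
\end{equation}

\paragraph{The forcing.}
Fix $n\ge1$. Let $f=f_n$ equal $\pm\wt(Q)/(L_nr_n^d)$ on each box $Q$ of level $n$, and $0$ elsewhere. Among the children of one parent that lie over one cube, give half the plus sign and half the minus sign. Then $\int_Q|f|=\wt(Q)$ for all boxes of level at most $n$, and $\int_Qf=0$ for all boxes of level $n-1$. In part (b), $\mathsf m=0.98\,t_*$, and $\sup_n\lambda_n\to1$ as $r_0\to0$. This gives the required bound on $|f_n|$.

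Let $\sigma_n$ be smooth and even, with $0\le\sigma_n(u)\le|u|^\gamma$, and with $\sigma_n(u)=|u|^\gamma$ for $|u|\ge\eps_n:=e^{-1/r_n}$.

\begin{lemma}\label{pot}
For each box $Q$ of level $k\le n$ we have $\cG(|f_n|\1_Q)\le Cr_k^{\xi+\theta/2}$. Also $\cG f_n\to0$ uniformly.
\end{lemma}

\begin{proof}
Consider a cylinder of radius $\rho\le r_0$ and duration $\rho^2$. We claim that the integral of $|f|$ over it is at most $C\rho^{d+\xi+\theta/2}$. If $r_i\le\rho\le r_{i-1}$ with $i\le n$, the cylinder meets a bounded number of boxes of level $i-1$. Since $r_{i-1}\le2\rho^{1/(1+\delta)}$, the claim follows from \eqref{weights}. If $\rho\le r_n$, it follows from $|f|\le Cr_n^{\xi+\theta/2-2}\le C\rho^{\xi+\theta/2-2}$.

We have $G_s(y)\le C(\sqrt s+|y|)^{-d}$. Summing over dyadic shells, the part of the kernel with $\sqrt s+|y|\le\rho$ contributes at most $C\rho^{\xi+\theta/2}$ to $\cG|f|$. For the first assertion take $\rho=r_k$, and bound the remaining part by $Cr_k^{-d}\wt(Q)$.

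For the second, cut the kernel off smoothly at a fixed $\rho$. What remains is uniformly continuous. Its convolution with $f_n$ tends uniformly to zero, because $f_n$ has total variation $\mathsf m$ and integral zero on each box of level $n-1$. Now let $\rho\to0$.
\end{proof}

It remains to prove \eqref{big}.

\paragraph{Notation.}
Let $\bu[g]$ denote $u_n[g]$ in part (a), and the pair $(u_n[g^+],-u_n[g^-])$ in part (b). Let $|\bu|$ be the sum of the absolute values of the components, and $M(\bu)$ the sum of their integrals over $\R^d$. In both parts $\bu$ satisfies \eqref{contr}, and $M(\bu[g](t))-\int_0^t\!\int g$ is a martingale. For a box $Q$ put
\[
\bu_Q=\bu[f\1_Q](t_Q),\qquad\ell(Q)=\wt(Q)-E|M(\bu_Q)| .
\]
Thus $\ell(Q)$ measures the mass lost through cancellation. At level $n$ the forcing in $Q$ has one sign, so $\ell(Q)=0$.

The next lemma says that the mass in a box survives only by becoming large, and that different boxes survive almost independently. It is proved in Section \ref{secX}.

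\begin{lemma}\label{X}
There is a constant $b$, depending only on $d,\alpha,q$, with the following property. Let $Q$ be a box of level $k\in[1,n]$ over the cube $I$. Write $r=r_k$, $K=K_k$ and $m_Q=K^{-b}r^d\nu(I)^q$. There are random variables $X_Q^+,X_Q^-\ge0$, measurable with respect to the increments of $W$ in the round of $Q$, such that:
\begin{itemize}
\item[\bf(a)] $EX_Q^\pm\le\wt(Q)$ and $E\big(\|\bu_Q\|_{L^1}-X_Q^+-X_Q^-\big)^+=O(r^\infty)$;
\item[\bf(b)] $E(X_Q^\pm\wedge m_Q)\le CK^{-1/2}\wt(Q)+O(r^\infty)$;
\item[\bf(c)] if $Q'\ne Q$ has the same parent, then for all four choices of signs
\[
E\big[X_Q^\pm;\,X_{Q'}^\pm>m_{Q'}\big]\le C\wt(Q)\frac{\wt(Q')}{m_{Q'}}+O(r^\infty).
\]
\end{itemize}
\end{lemma}

\begin{lemma}\label{induct}
Let $Q$ be a box of level $k-1$, where $1\le k\le n$. With the sum running over the children of $Q$,
\[
\ell(Q)\le\sum_{Q'}\ell(Q')+CK_k^{-1/2}\wt(Q)+O(r_k^\infty).
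\]
\end{lemma}

\begin{proof}
Write $r=r_k$ and $K=K_k$. Let $\mathcal E$ stand for any quantity of the form $CK^{-1/2}\wt(Q)+O(r^\infty)$. Call a child $Q'$ \emph{active} if $X_{Q'}^+\vee X^-_{Q'}>m_{Q'}$. By \eqref{flow}--\eqref{weights},
\begin{equation}\label{dilute}
\sum_{Q'}\frac{\wt(Q')}{m_{Q'}}\le r_{k-1}^{2-\delta}\Big(\frac{r_{k-1}}r\Big)^dK^br^{\theta-2}\le r^{\theta/2}\le\frac1K .
\end{equation}
So some child is active with probability at most $2/K$. By Lemma \ref{X} and \eqref{dilute},
\begin{align}
\sum_{Q'}E\big[\|\bu_{Q'}\|_{L^1};\ Q'\text{ is not active}\big]&\le\mathcal E,\label{inactive}\\
\sum_{Q'}E\big[\|\bu_{Q'}\|_{L^1};\ \text{a child other than $Q'$ is active}\big]&\le\mathcal E.\label{double}
\end{align}

Let $[t_j,t_{j+1})$, $j=0,1,\dots$, be the rounds into which the time interval of $Q$ is cut. Let $\mathbf v_j$ be the sum of $\bu_{Q'}$ over the children in round $j$. We first show that
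\begin{equation}\label{additive}
E\big\|\bu[f\1_Q\1_{[t_j,t_{j+1})}](t_{j+1})-\mathbf v_j\big\|_{L^1}=O(r^\infty).
\end{equation}
The balls $B_{Q'}=B(x_{I'},K^3r)$ of the children in this round are disjoint. On $B_{Q'}$, use \eqref{contr} to compare the first term in \eqref{additive} with $\bu_{Q'}$, and to compare the other summands of $\mathbf v_j$ with $0$. Outside all the balls, compare every term with $0$. The left side of \eqref{additive} is then at most
\[
2\sum_{Q'}\int_{B_{Q'}^c}\cG(|f|\1_{Q'})(t_{j+1},x)\,dx\le Ce^{-cK^2},
\]
because a round lasts $K^4r^2$.

Write $\bu=\bu[f\1_Q]$. Let $N$ be the index of the first round with an active child, and $N=\infty$ if there is none. Put
\[
a_j=E\big[\|\bu(t_j)\|_{L^1};N\ge j\big],\qquad e_j=E\big[\|\bu(t_{j+1})-\mathbf v_j\|_{L^1};N=j\big].
\]
Since $\{N\ge j\}\in\cF_{t_j}$, \eqref{contr} and \eqref{additive} give
\[
E\big[\|\bu(t_{j+1})-\mathbf v_j\|_{L^1};N\ge j\big]\le a_j+O(r^\infty).
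\]
Split the event into $\{N=j\}$ and $\{N>j\}$. We get
\[
a_{j+1}+e_j\le a_j+E\big[\|\mathbf v_j\|_{L^1};N>j\big]+O(r^\infty).
\]
Since $a_0=0$, summing over $j$ and using \eqref{inactive} shows that $\sum_je_j\le\mathcal E$.

By the martingale property, $E[M(\bu_Q)\,|\,\cF_{t_{j+1}}]$ differs from $M(\bu(t_{j+1}))$ by at most $\wt(Q)$. Hence
\[
E|M(\bu_Q)|\ge\sum_jE\big[|M(\mathbf v_j)|;N=j\big]-\sum_je_j-\wt(Q)P(N<\infty).
\]
The two subtracted terms are at most $\mathcal E$. In the first sum, keep only the event that exactly one child is active. By \eqref{inactive} and \eqref{double}, this sum is at least
\[
\sum_{Q'}E\big[|M(\bu_{Q'})|;\ Q'\text{ is the only active child}\big]-\mathcal E\ \ge\ \sum_{Q'}E|M(\bu_{Q'})|-\mathcal E .
\]
The lemma follows, since the weights are additive.
\end{proof}

Sum Lemma \ref{induct} over all boxes of levels $0,\dots,n-1$. This gives
\[
\ell(Q_0)\le C\mathsf m\sum_{k\ge1}K_k^{-1/2}+O(r_0^\infty).
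\]
By \eqref{weights}, we can fix $r_0$ so small that $\ell(Q_0)\le\mathsf m/2$ for all $n$. Then $E|M(\bu_{Q_0})|\ge\mathsf m/2$, which implies \eqref{big} in both parts. \qed

\section{Proof of Lemma \ref{X}}\label{secX}

We begin with a change of measure. A drift that is cheap to remove can contribute to an expectation only through very rare events.

\begin{lemma}\label{tilt}
Let $Z\ge0$ be a continuous semimartingale on $[0,T]$, with $Z_0$ deterministic and $dZ=(\beta_t+\beta_t')\,dt+dN_t$. Here $\beta,\beta'\ge0$, and $N$ is a local martingale with $d\langle N\rangle=V_t\,dt$, where $V_t>0$ whenever $\beta_t>0$. For $K\ge3$ and $\eps>0$ let
\[
F=\Big\{\int_0^T\frac{\beta_t^2}{V_t}\,dt\le\frac1K,\ \ \int_0^T\beta_t'\,dt\le\eps\Big\},
\]
with $0/0=0$. Then, for $\lambda>0$ and $0<m\le1$,
\[
E\big[(\lambda Z_T)\wedge m\big]\le2\lambda(Z_0+\eps)+mP(F^c)+e^{-K/8}.
\]
\end{lemma}

\begin{proof}
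Let $\tau$ be the first time at which one of the two integrals exceeds its bound, and let $\tau=T$ on $F$. Let $\mathcal L$ be the stochastic exponential of $-\int_0^\tau(\beta/V)\,dN$. Under $\mathcal L\cdot P$, the process $Z_{t\wedge\tau}-\int_0^{t\wedge\tau}\beta'$ is a local martingale that is bounded below. Hence $E[\mathcal LZ_\tau]\le Z_0+\eps$, and
\[
E\big[Z_T;\,F\cap\{\mathcal L\ge\tfrac12\}\big]\le2(Z_0+\eps).
\]
If $\mathcal L<\frac12$, then $\int_0^\tau(\beta/V)\,dN>\frac12$. This martingale has quadratic variation at most $1/K$, so that event has probability at most $e^{-K/8}$.
\end{proof}

Shift time so that the round of $Q$ is $[0,T)$, where $T=K^4r^2$. Let $U^+=u_n[f^+\1_Q]$. Let $U^-=-u_n[-f^-\1_Q]$ in part (a) of Proposition \ref{constr}, and $U^-=u_n[f^-\1_Q]$ in part (b). By Corollary \ref{comp}, $U^\pm\ge0$ and $|\bu_Q|\le U_T^++U_T^-$.

Let $U$ be either of $U^\pm$. Since $\sigma_n$ is even, $U$ solves \eqref{forced} with noise $W$ or $-W$, and we suppress this sign. Its forcing $g\ge0$ has total mass $\bar g\le\wt(Q)$ and is supported in $[0,T-K^2r^2]\times I$. We have $EU=\cG g$. Put $M_t=\langle U_t,1\rangle$.

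\paragraph{Proof of (a).}
Let $\chi$ be a standard cutoff that equals $1$ on $B=B(x_I,K^3r)$ and is supported in $2B$. Put
\[
\tilde X_t=\bar g+\int_0^t\!\!\int\chi\,\sigma_n(U)\,dW .
\]
Let $\tau$ be the first zero of $\tilde X$, and let $X_t=\tilde X_{t\wedge\tau}$. We take $X_Q^\pm$ to be the variable $X_T$ built from $U^\pm$. Then $EX_T=\bar g=EM_T$.

By the weak form of \eqref{forced},
\[
M_T-\tilde X_T=\langle U_T,1-\chi\rangle+\frac12\int_0^T\langle U_t,\Delta\chi\rangle\,dt .
\]
The Gaussian tails of $\cG g$ show that $E|M_T-\tilde X_T|=O(r^\infty)$. Optional stopping gives $E[\tilde X_T;\tau\le T]=0$. Therefore $E(M_T-X_T)^+\le E|M_T-\tilde X_T|$. Since the means agree,
\begin{equation}\label{MX}
E|M_T-X_T|=O(r^\infty).
\end{equation}
This proves (a). It also shows that it suffices to prove (b) with $M_T$ in place of $X_Q^\pm$. For that purpose put $\nu=\nu(I)$ and $A=(\nu/K^7)^q$.

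\paragraph{Proof of (b) in case (W).}
Let $\pi$ be the restriction of $\mu/\nu$ to $B(x_I,3r)$. This is a probability measure. Put
\[
h(x)=1+\frac1r\int|x-y|\,\pi(dy),\qquad Z_t=\langle U_t,h\rangle+\int_t^T\langle g_s,h\rangle\,ds .
\]
Then $h\ge1$, $h\le5$ on $I$, and $\frac12h''=\pi/r$. Since $U$ is continuous, mollifying $h$ shows that $Z$ has drift $r^{-1}\int U_t\,d\pi$.

Let $Y_t=\int U_t\1_{\{U_t\ge\eps_n\}}d\pi$. Split the drift into $\beta=Y/r$ and a remainder $\beta'\le\eps_n/r$. Since $2\gamma\ge1$, Jensen's inequality gives
\[
V_t\ge\nu\int\sigma_n(U_t)^2\,d\pi\ge\nu Y_t^{2\gamma}.
\]
We have $2-2\gamma=1/q\le1$. So on the event $\{\int_0^TY\,dt\le TA\}$, Jensen's inequality in time gives
\[
\int_0^T\frac{\beta_t^2}{V_t}\,dt\le\frac1{r^2\nu}\int_0^TY_t^{1/q}\,dt\le\frac{TA^{1/q}}{r^2\nu}\le\frac1K .
\]
Also $E\int_0^TY\,dt\le C\sqrt T\,\bar g$. With $\eps=T\eps_n/r=O(r^\infty)$, Markov's inequality therefore gives $P(F^c)\le C\bar g/(K^2rA)$.

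Take $b=7q$, so that $m_Q=rA$. Lemma \ref{tilt} gives
\[
E\big[(K^{-1/2}Z_T)\wedge m_Q\big]\le CK^{-1/2}\bar g+O(r^\infty).
\]
Finally, $h\ge\sqrt K$ outside $B'=B(x_I,(\sqrt K+3)r)$, so $M_T\le K^{-1/2}Z_T+\int_{B'}U_T$. There is no forcing in the last $K^2r^2$ units of time, so $EU_T\le C\bar g/(Kr)$. Hence $E\int_{B'}U_T\le CK^{-1/2}\bar g$, and (b) follows.

\paragraph{Proof of (b) in case (R).}
Here $A=r^\xi K^{-7q}$ and $(1-\gamma)\xi=(2-\alpha)/2$. By Lemma \ref{pot}, $\cG g\le A/4$. By \eqref{bdg}, the finite number $S_p=\sup_{t\le T,\,x}\|U_t(x)\|_p$ satisfies $S_p\le A/4+C_p(K^2r)^{(1-\gamma)\xi}S_p^\gamma$. Hence
\begin{equation}\label{mom}
S_p\le C_p(K^2r)^\xi .
\end{equation}

We next show that $U$ hardly ever exceeds $A$ while its mass is small. Let $s=(rK^{-b'})^2$, and extend $U$ by zero to negative times. Then
\[
U_t(x)\le s^{-d/2}M_{t-s}+\frac A4+\Xi_t(x),
\]
where $\Xi_t$ is the stochastic convolution over $[t-s,t]$. By \eqref{bdg} and \eqref{mom}, we can choose $b'=b'(\alpha,q)$ so that
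\[
\|\Xi_t(x)\|_p\le C_p(rK^{-b'})^{(1-\gamma)\xi}(K^2r)^{\gamma\xi}\le C_pA/K\qquad\text{for all }p .
\]
Let $F_0=\{\sup_{t\le T}M_t\le As^{d/2}/4\}$. On $F_0$, the inequality $U_t(x)>A$ forces $\Xi_t(x)>A/2$. Together with \eqref{mom}, this gives
\begin{equation}\label{nospike}
E\big[U_t(x);\ \{U_t(x)>A\}\cap F_0\big]=O(r^\infty).
\end{equation}
Take $b=7q+db'+1$. The maximal inequality for the nonnegative submartingale $M$ gives $m_QP(F_0^c)\le4\bar g/K$.

Let $h_t=1$ for $t\le T-K^2r^2$, and let it then increase linearly to $h_T=K$. Put $Z_t=h_tM_t+\int_t^T\langle g_{s'},1\rangle ds'$. Then $Z_0=\bar g$, $Z_T=KM_T$, and the drift of $Z$ is $\dot h_tM_t$. Split this drift as
\[
\beta_t=\dot h_tY_t,\qquad\beta_t'=\dot h_t(M_t-Y_t),\qquad Y_t=\int_BU_t\1_{\{\eps_n\le U_t\le A\}}\,dx .
\]
The lower bound on the kernel gives $V_t\ge c(K^3r)^{-\alpha}A^{-1/q}Y_t^2$. Since $\int_0^T\dot h_t^2\,dt\le r^{-2}$,
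\[
\int_0^T\frac{\beta_t^2}{V_t}\,dt\le CK^{3\alpha}r^{\alpha-2}A^{1/q}=CK^{3\alpha-7}\le\frac1K .
\]
By \eqref{nospike}, the Gaussian tails of $\cG g$ and the bound $\eps_n\le e^{-1/r}$, we have $E[\int_0^T\beta'dt;F_0]=O(r^\infty)$. So for any $N$, the choice $\eps=r^N$ gives $P(F^c)\le P(F_0^c)+O(r^\infty)$. Lemma \ref{tilt} with $\lambda=1/K$ now proves (b).

\paragraph{Proof of (c).}
If $Q$ and $Q'$ lie in different rounds, the variables are independent, and (c) follows from Markov's inequality. Otherwise let $X,X'$ be the martingales from the proof of (a). Their cutoffs are supported in balls of radius $2K^3r$ whose centers are at least $K^4r$ apart.

In case (W) they are orthogonal. Hence $E[X_TX_T']\le X_0X_0'$, which gives (c).

In case (R), each integrand has one sign. The upper and lower bounds on the kernel therefore give
\[
\Big|\frac{d\langle X,X'\rangle}{dt}\Big|\le\varrho\,\Big(\frac{d\langle X\rangle}{dt}\,\frac{d\langle X'\rangle}{dt}\Big)^{1/2},\qquad\varrho=CK^{-\alpha}.
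\]
Let $p=1/(1+\varrho)$. Then $p(p-1)(x^2+y^2)+2p^2\varrho\,xy\le0$ for all real $x,y$. By It\^o's formula, $(XX')^p$ is a supermartingale. Thus
\[
E\big[X_T^p;\,X_T'>m_{Q'}\big]\le(X_0X_0'/m_{Q'})^p .
\]
Put $\Theta=\exp(K^{\alpha/2})$, so that $\Theta^{1-p}\le2$. Then $x\le2x^p+x^2/\Theta$ and $x^p\le2x+\Theta^{-1/2}$ for all $x\ge0$. By \eqref{mom}, $EX_T^2\le C$. Since $\Theta^{-1/2}=O(r^\infty)$, (c) follows. \qed

\section{Proof of Corollary \ref{cor}}\label{seccor}

Call $r^{-1}\mu(3B)^p$ the cost of a ball $B$ of radius $r$. Sets that have covers of arbitrarily small cost are closed under countable unions. The complement of the support of $\mu$ is such a set.

(a) By \eqref{frost}, a cover of a bounded interval by evenly spaced balls of radius $r$ costs at most $Cr^{\eta(p-1)-1}$. Hence $q_c\le1+1/\eta$.

Under the second hypothesis, let $\eta''>\eta'$. There is a set $S$ with $\mu(S)>0$ such that $\mu(B(x,r))\ge cr^{\eta''}$ for $x\in S$ and $r\le1$. For $p=1+1/\eta''$, every ball $B$ that meets $S$ costs at least $c\mu(B)$. So $\cH_p(\mu)\ge c\mu(S)$, and $q_c\ge1+1/\eta'$. The hypothesis always holds with $\eta'=1$, because $\liminf_{r\to0}\mu(B(x,r))/r>0$ for $\mu$-a.e.\ $x$.

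(b) Let $\eta'\in[\eta,1]$, and choose $S\subset\mathbb N$ with lower density $\eta$ and upper density $\eta'$. Let $\mu$ be the law of $\sum_{j\in S}\epsilon_j2^{-j}$, where the $\epsilon_j$ are independent fair binary digits. With $s_n=|S\cap[1,n]|$, we have $\mu(B(x,2^{-n}))\asymp2^{-s_n}$ on the support. Therefore $\mu\in M_f^\eta$, and (a) gives $q_c\ge1+1/\eta'$. A cover of the support at scale $2^{-n}$ costs at most $C2^{n-(p-1)s_n}$. If $p>1+1/\eta'$, this tends to $0$ along a subsequence. So $q_c=1+1/\eta'$.

(c) Let $p_w$ and $l_w$ be the products of the weights and ratios along a word $w$. By strong separation, $\mu(B(x,r))\asymp p_w$ when $x$ is in the cylinder $w$ and $r\asymp l_w$. The same holds for any other choice of positive weights. The cover by cylinders of generation $n$ costs at most $C(\sum_ip_i^{\,p}/l_i)^n$, which tends to $0$ when $p$ exceeds the root. When $p$ is the root, let $\kappa$ be the self-similar probability measure with weights $p_i^{\,p}/l_i$. Then every ball $B$ costs at least $c\kappa(B)$, so $\cH_p(\mu)>0$.

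(d) For $p>2$, the set $\R\setminus\{0\}$ has covers of arbitrarily small cost, because the density is locally bounded there. A ball of radius $r$ that contains $0$ has cost comparable to $r^{(1-a)p-1}$. Together with (a), this gives $q_c=\max\{2,1/(1-a)\}$. \qed

\end{document}
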